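# Smooth projective spherical varieties of Picard rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth projective spherical variety of Picard rank one is homogeneous, horospherical, or one of twenty-one explicit Fano varieties, whose dimensions range from 5 to 41.

## 1. Introduction

### 1.1. Motivation

All varieties are complex. Let $G$ be a connected reductive group with Borel subgroup $B$. A normal $G$-variety is *spherical* if $B$ has a dense orbit in it. Toric varieties and flag varieties are spherical, and the smooth projective ones of Picard rank one are the projective spaces and the quotients by maximal parabolic subgroups. Two further classes have been treated.

**Theorem 1.1** ([Pa, Theorem 0.1]). *A smooth projective horospherical variety of Picard rank one is homogeneous, or it has rank one and is attached to one of the triples $(B_m,\omega_{m-1},\omega_m)$, $(B_3,\omega_1,\omega_3)$, $(C_m,\omega_i,\omega_{i+1})$, $(F_4,\omega_2,\omega_3)$, $(G_2,\omega_1,\omega_2)$.*

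The triples of type $C$ give the odd symplectic Grassmannians.

**Theorem 1.2** ([Ru]). *For semisimple groups, there are exactly six non-homogeneous smooth projective symmetric varieties of Picard rank one.*

These theorems do not cover all known examples.

**Example 1.3.** The following varieties are spherical of Picard rank one.

1. Pasquier's two-orbit varieties for $G_2\times \mathrm{PGL}_2$ and for $F_4$ [Pa].
2. General hyperplane sections of $\mathrm{IG}(2,6)$ and of $F_4/P_4$.

Pasquier raised the general spherical case in the introduction of [Pa]. Since then a combinatorial smoothness criterion has been found [Ga], spherical Fano varieties have been studied up to dimension four [DM], and spherical actions on flag varieties have been worked out in [Ni, AP1, AP2]. To our knowledge, it was not known whether the remaining examples are finite in number.

### 1.2. Statement of main theorem

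**Theorem 1.4.** *A smooth projective spherical variety of Picard rank one is homogeneous, or one of the varieties of Theorem 1.1, or one of $X_1,\dots,X_{21}$ in Table 1. The $X_i$ are smooth and pairwise non-isomorphic. None of them is homogeneous or horospherical under any group.*

In Table 1 we use Bourbaki's numbering and write $\omega_{14}=\omega_1+\omega_4$, $\alpha_{1223}=\alpha_1+2\alpha_2+\alpha_3$, and so on. Primes refer to further simple factors, and $M_{pq}=\mathbb C^p\otimes\mathbb C^q$. The weights are those of the equations of the $B$-stable prime divisors. These have degree one, except for those in brackets, which have degree two. The weights before the semicolon correspond to the closed orbits.

| | Type | Weights | Spherical roots (up to a factor) | Normal spaces of closed orbits | dim | index |
|---|---|---|---|---|---|---|
|$X_1$|$A_2$|$2\omega_1,2\omega_2;0$|$2\alpha_1,2\alpha_2$|$S^2\mathbb C^2$|5|3|
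|$X_2$|$A_2^2$|$\omega_{11'},\omega_{22'};0$|$\alpha_{11'},\alpha_{22'}$|$M_{22}$|8|5|
|$X_3$|$A_5$|$\omega_2,\omega_4;0$|$\alpha_{1223},\alpha_{3445}$|$\Lambda^2\mathbb C^4$|14|9|
|$X_4$|$E_6$|$\omega_1,\omega_6;0$|$2\alpha_{134}+\alpha_{25},2\alpha_{456}+\alpha_{23}$|$\mathbb C^{10}$|26|17|
|$X_5$|$G_2$|$2\omega_1;[2\omega_2],0$|$2\alpha_1,2\alpha_2$|$S^2\mathbb C^2$|8|4|
|$X_6$|$G_2^2$|$\omega_{11'};[\omega_{22'}],0$|$\alpha_{11'},\alpha_{22'}$|$M_{22}$|14|7|
|$X_7$|$G_2A_1$|$\omega_{11'};[\omega_2]$|$\alpha_{11'}$|$\mathbb C^2$|8|6|
|$X_8$|$F_4$|$\omega_3;\omega_1$|$\alpha_{2334}$|$\mathbb C^3$|23|8|
|$X_9$|$A_1^3$|$\omega_{11'},\omega_{11''},\omega_{1'1''};0$|all simple roots|$\mathbb C^2\oplus\mathbb C^2$|6|4|
|$X_{10}$|$D_4$|$\omega_1,\omega_3,\omega_4;0$|$\alpha_{123},\alpha_{124},\alpha_{234}$|$\mathbb C^4\oplus\mathbb C^{4*}$|14|10|
|$X_{11}$|$B_3$|$\omega_{13};\omega_2$|$\alpha_{13}$|$\mathbb C^2$|10|4|
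|$X_{12}$|$A_5$|$\omega_{14},\omega_{25};\omega_3$|$\alpha_{14},\alpha_{25}$|$M_{23}$|17|6|
|$X_{13}$|$E_6$|$\omega_{15},\omega_{36};\omega_4$|$\alpha_{15},\alpha_{36}$|$M_{24}$|37|7|
|$X_{14}$|$E_6$|$\omega_3,\omega_5;\omega_2$|$\alpha_{1334},\alpha_{4556}$|$\Lambda^2\mathbb C^5$|35|11|
|$X_{15}$|$F_4$|$\omega_2;\omega_{14},\omega_3$|$\alpha_{14},\alpha_{23}$|$M_{23}$|26|6|
|$X_{16}$|$D_4$|$\omega_{13},\omega_{14},\omega_{34};\omega_2$|$\alpha_1,\alpha_3,\alpha_4$|$\mathbb C^3\oplus\mathbb C^3$|15|5|
|$X_{17}$|$B_3$|$\omega_{13},\omega_2,\omega_2;\omega_1,\omega_3$|all simple roots|$\mathbb C\oplus\mathbb C^2\oplus\mathbb C^2$, $\mathbb C^2\oplus M_{22}$|13|5|
|$X_{18}$|$A_4$|$\omega_{13},\omega_{24};\omega_{14},\omega_2,\omega_3$|all simple roots|$\mathbb C^2\oplus M_{22}$|14|5|
|$X_{19}$|$A_5$|$\omega_{13},\omega_{35},\omega_{24};\omega_{15},\omega_2,\omega_4$|all simple roots|$\mathbb C^{3*}\oplus M_{32}$, $M_{22}\oplus M_{22}$|20|6|
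|$X_{20}$|$E_6$|$\omega_3,\omega_5,\omega_{16};\omega_1,\omega_2,\omega_6$|$\alpha_1,\alpha_6,\alpha_{234},\alpha_{245},\alpha_{345}$|$\mathbb C^{5*}\oplus M_{52}$, $\mathbb C^8_+\oplus\mathbb C^8_-$|40|12|
|$X_{21}$|$E_6$|$\omega_{12},\omega_{26},\omega_4;\omega_{16},\omega_3,\omega_5$|$\alpha_1,\alpha_2,\alpha_6,\alpha_{34},\alpha_{45}$|$\mathbb C^{5*}\oplus\Lambda^2\mathbb C^5$, $M_{32}\oplus M_{23}$|41|9|

*Table 1. The exceptional varieties.*

Here $X_1,\dots,X_6$ are Ruzzi's varieties and $X_7,\dots,X_{10}$ are those of Example 1.3. For $X_{11}$ see Remark 8.2. We have not found $X_{12},\dots,X_{21}$ in the literature.

### 1.3. Some consequences

**Corollary 1.5.** *A smooth projective spherical variety of Picard rank one and dimension at least $42$ is homogeneous, an odd symplectic Grassmannian, or of type $(B_m,\omega_{m-1},\omega_m)$.*

The proof lists the actions as well as the varieties. Reading off their ranks gives the following.

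**Corollary 1.6.** *A smooth projective $G$-spherical variety of Picard rank one and rank at least $6$ is homogeneous under its automorphism group.*

The bound is sharp, since $X_{19}$ has rank 5.

### 1.4. Outline of the proof

The normal space of a closed orbit is a multiplicity-free module. In Picard rank one it records all $B$-stable divisors but one, and the missing divisor has degree one. This leaves few ways to restore the missing spherical roots. We exclude most of them by producing a second closed orbit along which the variety would be singular. Pasquier and Ruzzi compared local models in this way in their settings.

Sections 2–4 set up the method. Sections 5–7 treat the three kinds of spherical roots, and Section 8 concludes.

## 2. Notations

Let $X$ be a projective spherical variety with class group $\mathbb Z$. After replacing $G$ by a finite cover, the spectrum $\hat X$ of its Cox ring is a factorial spherical $G\times\mathbb C^*$-variety.

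Let $\Delta$ be the set of $B$-stable prime divisors. We call them *vertices* and write $d(x)>0$ for the degree of $x$. Their equations give a basis of the weight lattice of $\hat X$, which we identify with $\mathbb Z^\Delta$. Let $\Sigma\subset\ker d$ be the set of spherical roots, from now on called *roots*. We write $\sigma_x$ for the coefficient of $x$ in $\sigma$. A combination of vertices is also regarded as a linear form on $\mathbb Z^\Delta$. The letters $R,R'$ denote sums of vertices, possibly zero.

Simple roots of $G$ are called *nodes*. We recall Luna's axioms ([Lu], [Ti, §30.11]). The coroot of a node $\alpha$ restricts to $\mathbb Z^\Delta$ in one of four ways:

- $\alpha^\vee=0$. Then $\alpha$ is *black*. All other nodes are *white*.
- $\alpha^\vee=x+y$ and $\alpha\in\Sigma$. Then $\alpha$ is *split*.
- $\alpha^\vee=2x$ and $2\alpha\in\Sigma$. Then $\alpha$ is *doubled*.
- $\alpha^\vee=x$. Then $\alpha$ is *paired* if $\alpha+\alpha'\in\Sigma$ for an orthogonal node $\alpha'$, in which case $\alpha'^\vee=x$. Otherwise it is *plain*.

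The vertices in $\alpha^\vee$ are the *colors* of $\alpha$. Two nodes share a color only if they are both split or are paired together. A color of a single node is *private*. A vertex which is not a color is *invariant*.

After rescaling, the roots are of three kinds. We number the nodes of the support.

1. **Edges** $[xy]=x+y-R$. These are the roots $a_n=\alpha_1+\dots+\alpha_n$ of type $A_n$, $n\ge1$. The interior nodes are black, and $x,y$ are the colors of the others.
2. **Loops** $2x-R$. These are $2\alpha$, $\alpha+\alpha'$, and the following roots, whose only white node is given in parentheses:
   - $b_n=2(\alpha_1+\dots+\alpha_n)$ $(\alpha_1)$ and $b_3'=\alpha_1+2\alpha_2+3\alpha_3$ $(\alpha_3)$;
   - $c_n=2(\alpha_1+2\alpha_2+\dots+2\alpha_{n-1}+\alpha_n)$, $n\ge3$ $(\alpha_2)$;
   - $d_n=2\alpha_1+\dots+2\alpha_{n-2}+\alpha_{n-1}+\alpha_n$, $n\ge3$ $(\alpha_1)$;
   - $f_4$ $(\alpha_4)$ and $g_2$ $(\alpha_1)$, equal to twice the highest short root.
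3. **Stars** $x-R$. These have two white nodes: a plain *head*, of color $x$, and a *pivot*. They are $b_n^*=\frac12b_n$ (head $\alpha_1$, pivot $\alpha_n$), $c_n^*=\frac12c_n$ (head $\alpha_2$, pivot $\alpha_1$), and $g_2^*=\alpha_1+\alpha_2$ (head $\alpha_2$, pivot $\alpha_1$).

The root $2\alpha$ is not divisible by $2$ in $\mathbb Z^\Delta$, whereas $c_n$ and $f_4$ are. A black node adjacent to a node of the support of a root lies in that support.

We call these data a *system*. Every system comes from a unique $X$. Indeed, the open orbit of $\hat X$ exists by [BP] and is unique by [Lo], and $\hat X$ is its embedding with colored cone spanned by $\Delta$.

Two roots are *linked* if they are not orthogonal. By [Br], $\Sigma$ is a basis of a root system. So its Dynkin diagram has no cycle, and has at most one multiple bond in each component. The coroot of $[xy]$ is $x+y$, and that of a loop $2x-R$ is $x$.

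The edges form a graph on $\Delta$. Since Cartan numbers are non-positive, every other vertex joined to $x$ or $y$ occurs negatively in $[xy]$. Remove each such vertex once from $R$. What remains is the *excess* $R'$ of the edge, and we write $[xy]=xy_{R'}$.

We write $\mathbb S$ for a spinor variety and $T$ for a one-dimensional central torus.

## 3. Local structure along closed orbits

### 3.1. Extremal vertices

A vertex $o$ *sees* a root if no node of its support has color $o$. The *localization* at $o$ is obtained by deleting $o$, the nodes of color $o$, and the roots that $o$ does not see.

A *witness against* $o$ is a nonzero element of $\mathbb Q_{\ge0}\Sigma$ whose only negative coefficient is that of $o$. The vertex $o$ is *extremal* if there is none.

**Proposition 3.1.** *The closed orbits of $X$ correspond to the extremal vertices. The variety $X$ is smooth if and only if, for each extremal $o$, we have $d(o)=1$ and the localization at $o$ is that of a multiplicity-free module $N$.*

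*Proof.* Closed orbits of $X$ correspond to the facets $\operatorname{cone}(\Delta\setminus o)$ whose relative interior meets the valuation cone. By Farkas' lemma this means that $o$ is extremal. The complement of the divisor $o$ has class group $\mathbb Z/d(o)$. By the local structure theorem [BLV], it is the product of an affine space and an affine spherical variety with a fixed point, for the Levi subgroup given by the remaining nodes. This variety is smooth exactly when it is a module, and this can be read on its combinatorial data [Ga, Theorem 1.2]. ∎

From now on systems are smooth. When an extremal vertex $o$ is fixed, $N$ denotes its module, and $e(\tau)=-\tau_o\ge0$ for a root $\tau$ of $N$.

### 3.2. Multiplicity-free modules

By [Ka, BR, Le], the data of $N$ are a product of *blocks*. Table 2 rewrites the lists of [Kn] and [Ga, §2]. We put $x_0=0$ and
$$\tau_i=x_i+x_{i+1}-x_{i-1}-x_{i+2},\qquad \rho=x_r+f-x_{r-1}.$$
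The *generators* are the vertices with a linear equation on $N$.

| Block | Roots | Generators | Modules |
|---|---|---|---|
| point | none | its vertex | $\mathbb C^n$ for $\mathrm{GL}_n$ or $\mathrm{Sp}_n$ |
| $\mathsf J_r$ | $2x_i-x_{i-1}-x_{i+1}$, $i<r$ | $x_1$ | $S^2V$, $V\otimes V'$, $\Lambda^2V$, $E_6$; for $r=2$ also $\mathrm{SO}_n$, $\mathrm{Spin}_7$, $G_2$, $\mathrm{Spin}_{10}$ |
| $\mathsf S_r$, $r\ge3$ | $\tau_1,\dots,\tau_{r-2}$ | $x_1,x_2$ | $V\oplus V^*$, $V\oplus\Lambda^2V$, $V\oplus V\otimes V'$ |
| $\mathsf Q_r$, $r\ge4$ even | $\mathsf S_r$ and $\rho$ | $x_2,f$ | $V^*\oplus\Lambda^2V$, $V^*\oplus V\otimes V'$ |
| $\mathsf Q'_r$ | $\mathsf Q_r$ and $x_{r-1}+x_r-x_{r-2}-f-t$ | $x_2,f$ | the same |
| $\mathsf T$ | $yy'$, $yz_t$, $y'z_{t'}$ | $y,y'$ | $M_{p2}\oplus M_{2q}$, $\mathbb C^8_+\oplus\mathbb C^8_-$ |
| $\mathsf W$ | $\mathsf Q'_4$ with $x_1$ in place of $t$ | $x_2$ | $\mathrm{GL}_3\otimes\mathrm{Sp}_4$ |
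| $\mathsf W'$ | $\mathsf W$ and $x_1+x_3-x_2-x_4-t$ | $x_2$ | $\mathrm{GL}_n\otimes\mathrm{Sp}_4$, $n\ge4$ |

*Table 2. Blocks without stars.*

We also put $\mathsf Q'_2=\mathsf S_4$, read backwards. There are two kinds of blocks with stars.

- One adds a star $t-t''$, with $t''$ invariant, at an end $t$ of $\mathsf J_2$, $\mathsf S_3$, $\mathsf S_4$ or $\mathsf T$. This replaces a factor $\mathrm{SL}_2$ by $\mathrm{Sp}_{2n}$, or $\mathrm{Spin}_7$ by $\mathrm{Spin}_9$.
- The block $\mathsf W^*$ of $\mathrm{GL}_3\otimes\mathrm{Sp}_{2n}$ is obtained from $\mathsf W$ by replacing $x_1$ by $z$ in $[x_3x_4]$ and adding the star $z-x_1$.

Here the *ends* are the vertices $t,t'$, and $x_r$ in $\mathsf J_r$ and $\mathsf S_r$. An end occurs in one root only. It is invariant, or else it is *colored*, which happens in two ways only. Its node may be attached by a simple bond to a split or paired node and followed by a black chain of type $A$. Or the module is $\Lambda^2\mathbb C^{2n+1}$ or that of $\mathrm{Spin}_{10}$.

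In a block, the total excess of a connected component of the graph is a single vertex, except in $\mathsf T$. We will often use the following.

> **(N)** If $e(\tau_i)=0$ for $i\le j-2$, then $d(x_{2i})=i\,d(x_2)$ and $d(x_{2i+1})=d(x_1)+i\,d(x_2)$ for indices up to $j$. Similarly $d(x_i)=i\,d(x_1)$ in $\mathsf J_r$, up to the first loop containing $o$.

### 3.3. Finding closed orbits

**Lemma 3.2.**
1. *If a linear form $\phi$ is non-negative on $\Sigma$, then $\phi(x)/d(x)$ attains its maximum at an extremal vertex.*
2. *If $o$ is the only extremal vertex, the number of generators of $N$ equals the number of roots that $o$ does not see.*
3. *Suppose that $o$ is extremal and sees all roots but $\sigma$. Let $g$ be a generator of $N$. Let $\phi$ be a sum of vertices other than $g$, with $\phi\le0$ on $\Sigma$ and $\phi(\sigma)<0$. Then $g$ is extremal.*

*Proof.* (1) Take $\psi$ positive on $\Sigma$. Among the vertices maximizing $\phi/d$, let $o$ maximize $\psi/d$. Given a witness against $o$, every vertex occurring positively in it would maximize $\phi/d$, and one of them would have larger $\psi/d$.

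(2) By (1), a form vanishing on $\Sigma$ is a multiple of $d$, so $|\Delta|=|\Sigma|+1$. In a module, the number of generators is the number of vertices minus the number of roots.

(3) A witness against $g$ has $\phi\ge0$, so it does not involve $\sigma$. No witness against a generator exists in a module. ∎

We say "$\phi$ shows that $x$ is extremal" when using (1). A form as in (3) is a *drain* for $g$. Most cases below end with an extremal vertex seeing something absent from §3.2, which is a contradiction.

### 3.4. Identifying the varieties

We label each system that survives by a *model* $(Z,H)$, omitting $H$ when the diagram makes it clear. Labels are checked as follows. The variety $Z$ has a closed $H$-orbit whose normal space is the module $N$. Hence $Z$ is $H$-spherical, since sphericality is detected on the normal space of a projective orbit (see [KP, §6.1], where this argument is credited to Brion). So the system of $(Z,H)$ is in our list.

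A system of the list is determined by its diagram, its dimension, its weights of degree one, and $|\Delta|-|\Sigma|=1+\dim\operatorname{Aut}^H(Z)$. These are read off from $Z$ and the $H$-module $H^0(Z,\mathcal O(1))$. For homogeneous $Z$, most of these branching rules are in [Ni, AP1, AP2].

## 4. Two reductions

If $\Sigma=\emptyset$, then $X$ is horospherical. We assume that $\Sigma\neq\emptyset$.

### 4.1. Contracting symplectic stars

Let $\tau=x-R$ be a star in a component $C_m$, $m\ge2$, whose pivot $\alpha_k$ is split or paired. Let $\pi$ be the root $\alpha_k$ or $\alpha_k+\alpha'$. The vertex $x$ occurs only in $\tau$ and $\pi$, with $\pi_x=-1$. Replace $C_m$ by the subsystem $C_k$ with long simple root $\alpha_k+\tau$, replace $\pi$ by $\pi+\tau$, and delete $x$ and $\tau$. The result is a system, the *contraction*.

**Lemma 4.1.** *The contraction of a smooth system is smooth.*

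*Proof.* Let $o$ be extremal in the contraction. If $o$ was extremal before, its localization either loses the point block $x$, or has a block with a star replaced by the block it was derived from.

Otherwise take a witness against $o$. Its coefficient of $\tau$ is at least that of $\pi$. Removing the surplus gives a witness in the contraction, unless it gives $0$. So $R$ is a multiple of $o$. Then $x$ is extremal and $o$ is a generator of the module at $x$: in either case a witness, corrected by a multiple of $\tau$, would be a witness against $o$ in the contraction. Hence $d(o)=1$. The localization of the contraction at $o$ is the localization of this module at its generator $o$, which is again a module. ∎

Until Section 8 we assume that there is no such star.

### 4.2. Disconnected systems

Two roots are *related* if a color of the support of one occurs in the other, or is a color of its support. This generates an equivalence relation, whose classes we call *pieces*. The system is *connected* if there is one piece, and every vertex occurs in a root or is a color of a support.

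Given a piece, sum $d(x)x$ over the vertices occurring positively in its roots. This form is non-negative on $\Sigma$. So *each piece has an extremal vertex which is positive on one of its roots.*

**Proposition 4.2.** *A disconnected system gives a projective space, a quadric, a spinor variety, $E_6/P_1$ or $E_7/P_7$.*

*Proof.* Each piece is seen in its entirety, from another piece or from a vertex belonging to no piece. So it is a block, and its generators are extremal. If its diagram is attached to the rest, one of its ends occurs in a root of another piece. Hence, if no end is shared, the system is a product of blocks and $X$ is a projective space.

Suppose that an end $t$ is shared. No extremal vertex sees two roots containing $t$. So exactly two pieces contain $t$, and there is nothing else. Each of them is a single root or the block of $\mathrm{Spin}_9$. If $t$ is invariant, $X$ is the quadric defined by equating the two quadratic invariants.

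If $t$ is colored, §3.2 leaves a root $\alpha+\alpha'$ together with a root $\alpha+\alpha'$, $d_3$ or $d_4$. The models are $(\mathbb S,\mathrm{SO}_{2m}\times\mathrm{SO}_4)$, $(E_6/P_1,A_5A_1)$ and $(E_7/P_7,D_6A_1)$. A root $\alpha+\alpha'$ may also be replaced by $\alpha$, which replaces the factor $A_1$ by its torus. ∎

In Sections 5–7 the system is connected. In Sections 5 and 6 it has no star.

## 5. Systems with loops

### 5.1. Loops and edges together

A loop is a sum of two roots of $G$ whose coroots agree on $\Sigma$. Hence $\langle\tau^\vee,\lambda\rangle\le-2$ whenever a loop $\lambda$ is linked to an edge $\tau$. No block contains such a pair.

**Proposition 5.1.** *If there are both loops and edges, then $\Sigma=\{2o-a-b,\ a+b-o-t\}$.*

*Proof.* Suppose first that no extremal vertex carries a loop. Take linked $\lambda$ and $\tau=[ou]$. The extremal vertices lie on $\tau$, so we may assume that $o$ is one. Then $\lambda_u\ge-1$ and $\lambda_o<0$. Thus $\lambda$ has a multiple bond with every edge at $o$, and $\tau$ is the only such edge.

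If $\lambda_u=0$, then $u$ is not extremal, as it would see $-2o$. But $N$ has at least two blocks, against Lemma 3.2(2). So $u$ is the end of $\mathsf J_r$ and $\tau=o+u-x_{r-1}-R$, with $R$ outside this block. If $R\neq0$, the degree on the other blocks is a drain for $x_1$, which carries a loop. If $R=0$, then $\lambda+\tau$ (when $\lambda_o=-1$) or $\lambda+2\tau$ (when $\lambda_o=-2$, so $r=2$) has positive degree. Both are contradictions.

So let $\sigma=2o-R$ with $o$ extremal. Then $d(R)=2$, and $R$ is supported on an edge $\tau$ linked to $\sigma$. If $R=2a$, then $o$ is the only extremal vertex, so $N$ is $\mathsf W$ or $\mathsf W'$. Counting multiple bonds gives $a=f$, and then $2d(x_2)=d(f)=1$. So $R=a+b$ and $\tau=[ab]$, and no other edge meets $R$. By (N) the block is $\mathsf S_3$. ∎

If the edge is a simple root, the loop is $2\alpha$, $\alpha+\alpha'$, $b_n$ or $d_n$ at the tail of an orthogonal diagram. The model is $(\mathrm{OG}(k,n+2),\mathrm{SO}_n\times\mathrm{SO}_2)$. Otherwise the pair is $(\alpha+\alpha',a_n)$, $(d_3,a_3)$ or $(d_4,a_5)$. The models are $(\mathrm{OG}(2,2n),\mathrm{GL}_n)$, $(E_6/P_2,D_5T)$ and $(E_7/P_1,E_6T)$.

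### 5.2. The case of a single loop

Let $\Sigma=\{2o-R\}$. If all vertices of $R$ are invariant, we get a projective space, a quadric, $(\mathrm{Gr}(2,2n),\mathrm{Sp}_{2n})$ or $(E_6/P_1,F_4)$.

Otherwise, each color in $R$ must give a point block at $o$. If $R=a+b$, then $a$ and $b$ are extremal too, and each sees a block $\mathsf J_2$. Going through the loops gives the following list.

- **$R=a$.**
  - $\alpha+\alpha'$ in $A_nA_1$, $d_3$ in $A_4$, $d_4$ in $D_5$: projective spaces.
  - $\alpha+\alpha'$ in $C_nA_1$, $b_3'$ in $B_4$: quadrics.
  - $\alpha+\alpha'$ in $B_nA_1$ and in $G_2A_1$: $\mathbb S$ and $X_7$.
- **$R=2a$.**
  - $\alpha+\alpha'$ or $d_n$ in $D_m$, $b_n$ in $B_m$: $(\mathrm{OG}(k,n+1),\mathrm{SO}_n)$.
  - $\alpha+\alpha'$ in $C_nA_1$ and in $B_3$: a Lagrangian Grassmannian and $X_{11}$.
  - $b_2$ in $C_3$, $c_n$ in $C_{n+1}$: $\mathrm{Gr}(3,2n+2)$.
  - $d_3$ in $B_4$, $b_3$ in $F_4$, $c_3$ in $F_4$: $F_4/P_1$, $E_6/P_2$ and $X_8$.
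- **$R=a+b$.**
  - $\alpha+\alpha'$: a Grassmannian.
  - $d_3$ in $A_4$ or $A_5$: $\mathbb S$.
  - $d_4$ in $D_5$: $E_6/P_1$.

### 5.3. The case of several loops

Let $\sigma=2o-R$ with $o$ extremal. In a block $\mathsf J_r$ of $N$, the loop at $x_j$ has $e>0$ exactly when $x_j\in R$. The sequence $0,d(x_1),\dots,d(x_r)$ is concave, and its slope drops by $e$ at such a $j$.

Since $d(R)=2$, this leaves the rows of Table 3 and two more cases. If $R=x_2$ and $e=2$, then $r=3$, and $x_1$ is extremal and sees a multiple bond. If $R=x_1+x_r$ with $r\ge3$, then $x_1$ is extremal and sees $x_r$ in two roots.

By §2, or by [Wa], the linked pairs of loops are the following: two roots $2\alpha$; two roots $\alpha+\alpha'$; $2\alpha$ with $\alpha+\alpha'$, $b_n$ or $d_n$; $d_3$ with $d_3$, $b_2$ or $c_n$; $d_5$ with $d_5$. Together with the rule on colored ends and the indivisibility of $2\alpha$, this gives the last column.

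| $R$ | $e$ | Models |
|---|---|---|
| $x_1$ | 1 | projective spaces |
| $x_1$ | 2 | $(\mathrm{Gr}(r,n),\mathrm{SO}_n)$, $(\mathbb S,\mathrm{SO}_{2p+1}\times\mathrm{SO}_{2q+1})$, $(E_6/P_1,C_4)$ |
| $x_1$ | 3 | $X_5$, $X_6$ |
| $x_2$ | 1 | $(\mathrm{Gr}(r,2r),\mathrm{SO}_{2r})$, $(\mathbb S,\mathrm{SO}_{2p}\times\mathrm{SO}_{2q})$, $(E_7/P_7,A_7)$ |
| $2x_1$ | 1 | $(\mathrm{LG},\mathrm{Sp}\times\mathrm{Sp})$, $(\mathrm{Gr}(k,2n),\mathrm{Sp}_{2n})$ |
| generators of two blocks | 1 | $(\mathrm{LG},\mathrm{GL})$, $(\mathrm{Gr},\mathrm{GL}\times\mathrm{GL})$, $(\mathbb S,\mathrm{GL})$, $(E_7/P_7,E_6T)$ |
| $x_1+x_2$, $r=2$ | 1 | $X_1,\dots,X_4$ for an invariant end; $X_{12},X_{13},X_{14}$ for a colored end |

*Table 3. Systems with several loops.*

## 6. Systems of edges

Now all roots are edges. We first determine $\Sigma\subset\mathbb Z^\Delta$, which we call the *shape*. The diagrams are found in §6.6.

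**Proposition 6.1.** *The shape is a single edge, a block, or a row of Table 4.*

| | Shape | Models |
|---|---|---|
|1|$oa,ob,oc$|$(\mathrm{LG}(3,6),A_1^3)$, $(F_4/P_1,D_4)$|
|2|$oa,ob,oc,ab_t$|$(\mathrm{LG},C_nA_1^2)$|
|3|$ou_v,ov_u$|$(G_2/P_2,A_2)$|
|4|a path, with excess $t$ and $t'$ on its extreme edges|$(\mathrm{Gr},\mathrm{GL}_p\times\mathrm{GL}_q\times\mathrm{GL}_1)$, $(\mathbb S,\mathrm{GL}_n\times\mathrm{GL}_1)$|
|5|$uo_t,ov_t$|$\mathrm{IG}(2,5)$, $(B_m,\omega_{m-1},\omega_m)$ under $D_mT$, $(B_3,\omega_1,\omega_3)$ under $A_3T$|
|6|$vo_t,ou,ua_t$|$(X_2,A_2A_1T)$, $(X_3,A_4T)$|
|7|$ou_a,ov_b,ab_{o+u}$|$X_{17}$|
|8|$ou_a,ov_b,ab_o,ay_u$|$(\mathrm{OG}(3,10),\mathrm{GL}_5)$, $(E_6/P_3,D_5T)$|
|9|$ou_a,ov_b,ab_o,ay_u,by_v$|$X_{19},X_{20},X_{21}$|
|10|$vo_a,ou,ua_t$|$(\mathrm{IG}(k+1,2k+3),C_kA_1T)$|
|11|$vo_a,ou,ua,ay_v$|$(F_4/P_2,B_4)$|
|12|$vo_b,ou,ua,ab_v$|$X_{18}$|
|13|$vo,ou_a,ay_u,yz$|$(\mathbb S,\mathrm{GL}_3\times\mathrm{SO}_4)$, $(E_6/P_1,A_4A_1T)$|
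|14|$vo,ou_{a+b},ab_u$|$(\mathrm{Gr}(3,6),\mathrm{Sp}_4\times\mathrm{GL}_2)$|
|15|$vo,ou,ua_t,ay,yz$|$(\mathbb S,\mathrm{GL}_3\times\mathrm{SO}_{2n})$, $(E_7/P_7,A_6T)$|
|16|$vo,ou,ua_v,ay,yz,zz'$|$(\mathbb S,\mathrm{Spin}_7\times\mathrm{SO}_6)$|
|17|$vo,ou,uv_t,ua,ay,yz,zz'$|$(\mathbb S,\mathrm{Spin}_7\times\mathrm{SO}_{2n})$|
|18|$vo,ou_b,ua_t,ab$|$(\mathrm{Gr}(3,n+4),\mathrm{Sp}_4\times\mathrm{GL}_n)$|
|19|$vo,ou_b,ua_v,ab$|$(\mathrm{IG}(3,8),C_2C_2)$|
|20|$vo,ou_b,ua_y,az,by_u$|$(\mathrm{OG}(3,2n),\mathrm{GL}_n)$, $(E_7/P_2,E_6T)$|
|21|$vo,ou,ua_t,ub_{t'},ab$|$(\mathrm{Gr}(k,n+4),\mathrm{Sp}_4\times\mathrm{GL}_n)$|
|22|$vo,ou,ua_t,ub_v,ab$|$(\mathrm{IG}(k+1,2k+4),C_kC_2)$|
|23|$ou_t,uv_{t'},vo_{t''}$|$(\mathrm{Gr}(2,n),\mathrm{GL}\times\mathrm{GL}\times\mathrm{GL})$, $(E_6/P_1,D_4T^2)$|
|24|$ou_t,uv_t,vo_t$|$X_9,X_{10},X_{16}$|
|25|$ou_t,uv_t,vo$|quadrics, $(\mathbb S,\mathrm{SO}_3\times\mathrm{SO}_{2n})$|
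|26|a triangle with a pendant path, with excess $t$ on the last edge|$(\mathbb S,\mathrm{SO}_{2p+1}\times\mathrm{SO}_{2q})$|

*Table 4. Systems of edges.*

Fix an extremal vertex $o$ lying on the largest possible number $p\ge1$ of edges $[ou_i]$. Each $u_j$ occurs in the other edges at $o$, so $1+d(u_i)\ge\sum_{j\ne i}d(u_j)$. Hence $p\le3$.

### 6.1. First cases

If $p=3$, the three edges have no excess. Any other edge must join two of the $u_i$, and two such edges would give a Cartan product $4$. We get rows 1 and 2.

In §§6.2–6.4 we have $p=2$. Write
$$\sigma=o+u-v-R,\qquad \sigma'=o+v-u-R',\qquad d(R)+d(R')=2.$$
If these are linked, then $R=v$ and $R'=u$, which is row 3. Assume that they are not. Comparing $\langle\tau^\vee,\sigma\rangle$ with $\langle\sigma^\vee,\tau\rangle$ gives the following rule, and its analogue for $v$.

> **(∗)** An edge $\tau$ of $N$ containing neither $u$ nor $v$ meets $R$ if and only if $e(\tau)>0$ or $\tau_u<0$. An edge $[uy]$ with $y\neq v$ has $y\in R$ and is linked to $\sigma'$. It has $e=1$ if and only if $y$ occurs once in $R$. Finally $e([uv])=1$.

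At most one root is linked to both $\sigma$ and $\sigma'$.

### 6.2. The case $R=a$, $R'=b$, with no edge $[uv]$

Here $d(a)=d(b)=1$ and $d(u)=d(v)$.

**(1) No edge of $N$ contains $u$ or $v$.** If none contains $a$ or $b$, we get row 4 or 5. So assume that one does.

Suppose that neither $u$ nor $v$ is an end. Then $u+v$ shows that one of them, say $u$, is extremal. It sees the isolated edge $\sigma'$ linked to another edge, hence a block $\mathsf Q_r$ with $x_r=o$. Then $o$ sees a path without excess, a contradiction. So say $u$ is the end of a block, on an edge at $a$.

- *No root has $e>0$.* Then $a$ is a leaf, and by (N) its edge is $a+y-u$. The vertex $y$ is extremal and sees a path with excess $a+b$.
- *Some root has $e>0$, and $a=b$.* Again there is one edge at $a$, now $a+y-u-eo$. The form $y+u+v$ gives an extremal vertex. It sees a path with excess $2a$, or two linked isolated edges.
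- *Some root has $e>0$, and $a\ne b$.* That root is $[ab]=a+b-o-y$. Any other edge at $a$ has end $u$, and any other edge at $b$ has end $v$. We get rows 7, 8 and 9.

**(2) There is an edge $[ua]$, and $a=b$.** It has a multiple bond with $\sigma'$, and $v$ lies on no edge of $N$. If $a$ is a leaf, (∗) and (N) show that the block is $\mathsf S_3$, which gives row 10. A second edge $[ay]$ has $e=0$, since there is no second multiple bond. So its end is $v$, and the degrees give row 11.

**(3) There is an edge $[ua]$, and $a\neq b$.** If $e([ab])>0$, the degrees give $[ab]=a+b-u-o$ and $[ua]=u+a-o-b$. This is a path of $N$ without excess. So only $[ua]$ and $[vb]$ can have $e>0$. There are three subcases.

*(a) The vertex $v$ is an end.* If it is the end on $[ua]$, then $[ua]=u+a-o-v$, which is row 10 reversed. Otherwise $v=x_r$ and $b=x_{r-1}$ in a block $\mathsf S_r$.

If this block does not contain $u$, then $r=3$. The other vertex of its edge is extremal and sees a path with too much excess.

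If it contains $u$, then $u=x_1$, and $r$ is even because there is no cycle. For $r=4$ we get row 12. For $r\ge6$, the form $v+x_1+x_3+\dots+x_{r-1}$ is negative on the two extreme edges of the path and zero on the others. A witness against $a$ omits these two edges, and hence all edges. So $a$ is extremal, and it sees two linked paths of at least two edges each.

*(b) The edge $[vb]$ lies in the block of $[ua]$.* The two edges lie in different components of the graph of $N$, as there is no cycle. So the block is $\mathsf Q_r$, say with $[ua]=\rho$. The choice $v=x_1$ gives a cycle. So $v=x_{r-1}$, and $r=4$ by (N). Now $\rho$ has a multiple bond with $\sigma'$, which forces $u=f$. Then $u+v+x_1$ shows that $x_1$ is extremal. It sees four roots of type $B_4$.

*(c) The remaining cases.* The leaf $u$ has a neighbor of degree one, and every root of $N$ negative on $u$ contains $a$. So $u=x_1$ in $\mathsf S_r$, $\mathsf Q_r$ or $\mathsf Q'_r$. In the last two cases $f$ or $f-t$ shows that $f$ is extremal, and it sees a path with excess on both sides of $o$. The same applies to $v$ if it lies on an edge of $N$.

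We get a path with an end on each extreme edge. If the two ends coincide and the path has at least five vertices, its third vertex is extremal and sees both occurrences. This leaves rows 4 and 6.

### 6.3. The case $R'=0$, with no edge $[uv]$

Here $d(u)=d(v)+1$. Only edges at $u$ can have $e>0$ or have $v$ as an end.

**(1) No edge of $N$ contains $u$.** If $u$ is not an end, then no edge meets $R$. So $v$ is extremal and the shape is $\mathsf S_4$.

Otherwise exactly one edge meets $R$. So $u=x_r$ and $x_{r-1}\in R$ in a block $\mathsf S_r$, and $r\le5$ by (N).

- For $r=3$, either $R=x_1+x_2$, which is row 14, or $x_1$ is extremal and the shape is $\mathsf Q_4$.
- For $r=4$ we get row 13.
- For $r=5$, the form $x_1+x_3+u+v$ shows that $x_1$ is extremal. It sees row 13.

**(2) Exactly one edge $[ua]$ of $N$ contains $u$.**

*Suppose $R=2a$.* A second edge at $a$ would give a second multiple bond, and the block is $\mathsf S_3$, with an end $t\neq v$. Then $u+v+t$ shows that $v$ or $t$ is extremal. It sees two linked edges with a common vertex.

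*Suppose $R=a$.* If $v$ is an end, then $u=x_{r-1}$ in $\mathsf S_r$ and $d(x_{r-2})=d(x_{r-3})=2$. So $r=4$ or $6$, which gives $\mathsf W$ or row 16. If $v$ is not an end, (∗) and (N) leave the following.

- $u=x_1$ in $\mathsf S_r$, $\mathsf Q_r$ or $\mathsf Q'_r$. The shape is the block of the same kind with index $r+2$.
- $u=x_4$ in $\mathsf S_5$. This is row 15.
- $u=f$ in $\mathsf W$ or $\mathsf W'$. These are rows 16 and 17.
- $u=x_5$ in $\mathsf S_6$, or $u=f$ in $\mathsf Q_4$ or $\mathsf Q'_4$. Then $x_1+x_3+u+v$ shows that $x_1$ (in the first case) or $v$ (in the others) is extremal. It sees row 13 or 15.

*Suppose $R=a+b$.* Every edge at $b$ is negative on $u$.

- No edge contains $b$. If $v$ is not an end, then $v-b$ shows that $v$ is extremal, and it sees too much excess. If $v$ is an end, the block is $\mathsf S_4$ by (N). This is row 18 reversed.
- There is an edge $[ab]$. It equals $a+b-u$, and the block is $\mathsf S_4$. We get rows 18 and 19.
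- Otherwise the block is $\mathsf Q_4$, with $u=x_3$ and $b\in\{x_4,f\}$. For $b=f$ we get row 20. For $b=x_4$, the vertex $f$ is extremal and sees $b$ as excess twice.

**(3) There are two edges $[ua]$, $[ub]$.** They are $u+a-o-b-R_1$ and $u+b-o-a-R_2$, with $d(R_1)=d(R_2)=d(v)>0$. This excludes $\mathsf W$ and $\mathsf W'$. In $\mathsf T$ it forces $u=z$, which gives rows 21 and 22.

In a path, (N) forces $u=x_3$, and the absence of cycles forces the block $\mathsf S_5$. The sum of the distinct vertices among $x_1,u,x_5,v$ shows that $x_1$, $x_5$ or $v$ is extremal. It sees three edges at $u$ and no triangle.

### 6.4. The case of a triangle

Suppose that $[uv]$ is an edge.

**(1) No other edge of $N$ contains $u$ or $v$.** Suppose first that there are only three roots. If $R'=0$, then $u+v$ shows that $v$ is extremal, and we get $\mathsf T$ or row 25. Otherwise each edge has one vertex as excess. If exactly two of these coincide, the third is extremal and sees both. So we get rows 23 and 24.

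If there are more roots, one of them is negative on a vertex of the triangle. We may assume that this vertex is $u$: if only $o$ is concerned, then $u+v$ gives another extremal vertex of the triangle, and we start from there. So the block is $\mathsf Q_r$, with $u=x_r$ and $v=f$.

If no $\tau_i$ has $e>0$, then $R=x_{r-1}$ and $r=4$. In that case $x_2$ is extremal and sees $x_3$ as excess twice. If some $\tau_i$ has $e>0$, it meets both $R$ and $R'$. It is not $\tau_{r-2}$, which would be a branch point with a multiple bond. So $R=x_{r-2}$, and $R'=x_{r-3}$ is a leaf. Thus $r=4$, which is row 9.

**(2) There is another edge $[ua]$.** It has a multiple bond with $\sigma'$. A further edge at $v$ would give a second multiple bond, so $v$ is a leaf of $N$. For the same reason $e([ua])=1$.

If $R=a$ and $R'\ne0$, the degrees give $[ua]=u+a-v-o$. So $u=x_2$ and $v=x_3$ in $\mathsf S_4$ or $\mathsf Q_4$, with $d(x_4)=2d(u)-2$. In $\mathsf S_4$, the form $u+v$ gives $d(u)=1$. In $\mathsf Q_4$ we get $d(f)=2-d(u)$. Both are impossible.

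So $R'=0$, and $[ua]$ is the only root of $N$ negative on $v$.

*Suppose that $[uv]$ has no excess.* Then $d(v)=1$, $R=a$ and $d(u)=d(a)=2$.

- If $v=x_1$, all further vertices of the path have degree $2$. This excludes $\rho$ and gives row 26.
- If $v=f$ in $\mathsf W$ or $\mathsf W'$, there are two multiple bonds.
- If $v=f$ in $\mathsf Q'_r$, then $r=4$. The form $x_2-t$ shows that $x_2$ is extremal, and it sees a triangle with one pendant edge.

*Suppose that $[uv]$ has excess.* Then $v,u,a$ are $x_{r-1},x_{r-2},x_{r-3}$ in $\mathsf S_r$. The degree of $[ua]$ gives $d(x_{r-3})=d(x_{r-4})\le2$. So $r=5$ or $7$, and $r=7$ is row 17.

For $r=5$, either $R=a$, which is $\mathsf W'$, or $R=a+b$. By (∗), $b$ is a new vertex, $x_1$ or $x_5$. The first two give rows 21 and 22. In the third, $x_2-x_5$ shows that $x_2$ is extremal, and it sees $x_5$ twice.

### 6.5. The case $p=1$

Write $\sigma=o+u-R$. We show that $\Sigma=\{\sigma\}$. As in (∗), the neighbors of $u$ in $N$ lie in $R$, and an edge not containing $u$ meets $R$ if and only if it is negative on $o$ or $u$.

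**Step 1: no vertex lies on two edges of $N$.** Otherwise some block $N_1$ has a generator on two edges. This generator is not extremal, by the choice of $o$, so it has no drain. Hence $R$ contains no end other than $u$, and meets no block besides $N_1$ and the block of $u$.

Suppose that $u\notin N_1$. By the same argument the block of $u$ is a point or $\mathsf S_3$. If $u$ lies on an edge $uy_t$, then $y+t$ is a drain. Otherwise $u$ or $\pm(x_1-x_2)$ gives an extremal vertex in the block of $u$, and it sees $N_1$ with the additional excess $o$. So $u\in N_1=N$.

*The block $\mathsf T$.* By Lemma 3.2(2) an end is extremal. It cannot see $\sigma$, so it is $u$. Then exactly two edges meet $R$, with excess $u$ and $o$. Their common vertex $y$ has degree one, so $R=2y$. This gives two multiple bonds.

*The blocks $\mathsf W,\mathsf W'$.* If $u$ is $x_2$ or $x_4$, then $x_1+x_3\,(+2t)$ is a drain. If $u=x_1$, then $R$ contains $x_2$ and meets $[x_3x_4]$, which gives a cycle or a second multiple bond. In the other cases the same two constraints determine $R$.

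- For $u=f$ we get $R=x_4$, and $\sigma+\tau_1+[x_3x_4]=o$.
- For $u=x_3$ we get $R=x_2+x_4$ in $\mathsf W$. For $u=t$ we get $R=x_1$. In both cases the equations $d(\Sigma)=0$ give $d(f)=0$.

*The blocks $\mathsf S_r,\mathsf Q_r,\mathsf Q'_r$.* Call $f$ and the $x_{2i+1}$ *odd*, and the other vertices *even*. The sum of the odd vertices vanishes on the roots of $N$ and is not a drain. So it is non-negative on $\sigma$, and some odd vertex $o'$ is extremal. In particular $u$ is not an even vertex lying on an edge. Nor does $u$ lie on two edges of $N$, since $o'$ would see three edges at $u$. The following cases remain.

1. $u$ is an even end. Then $R$ is even, and $o'$ sees $\sigma$ linked to a path with an even number of vertices.
2. $u=x_r$ with $r$ odd. If $o'=x_1$, it sees $\mathsf Q_{r-1}$. So $R=x_{r-1}$ and all $e$ vanish, against $d(u)>d(x_{r-1})$. If $o'=u$, exactly one edge has $e=1$. The sum $\tau_1+\tau_3+\dots+\tau_{r-2}$ shows that it is one of these summands and that $d(x_{r-1})=1$. It is $\tau_{r-2}$, as there is no cycle. This contradicts (N).
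3. $u=x_1$ in $\mathsf S_r$. The sum of $x_r$ and the even vertices of the path is a drain for $u$, which lies on two edges.
4. $u=x_{r-1}$ in $\mathsf S_r$, $r\ge6$. Then $x_{r-2}+x_r$ is a drain.
5. $u=f$ and $r\ge4$. Then $x_{r-1}+x_r\,(+2t)$ is a drain.
6. $u=x_{r-1}$ in $\mathsf Q_r$. Then $\rho$ is linked to two edges, so $o'=f$. It sees a path with an odd number of edges and excess on the last but one.
7. $u=x_1$ in $\mathsf Q_r$ or $\mathsf Q'_r$, $r\ge2$. Then $f$ is extremal: for $r=2$ it is $o'$, and for $r\ge4$ it is not in $R$, as there is no cycle. So $R=x_2+kf$ with $k\le1$, and
$$\sigma+\tau_2+\tau_4+\dots+\tau_{r-2}+\rho=(1-e(\rho))\,o+(1-k)f .$$
This forces $k=0$, $e(\rho)=2$ and $r=2$. Then $x_1+x_2+2t$ shows that $t$ is extremal, and it sees a triple bond.

**Step 2.** The vertex $u$ lies on no edge $uy_t$ of $N$, since $y+t$ would be a drain for $u$. Suppose that $\tau=y+y'-t-eo$ is linked to $\sigma$, where $y$ occurs in $R$ at least as often as $y'$. Then $y'-y$ shows that $y'$ is extremal. So $R=y+ky'$ with $k\le1$, and no other root is linked to $\sigma$.

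If $t\ne u$, then $u$ is extremal and sees too much excess. So $\sigma+\tau=(1-e)o+(1-k)y'$, whence $k=0$ and $e=2$. Now $u+y$ shows that $u$ is extremal, and it sees the excess $2o$.

This proves Proposition 6.1. ∎

### 6.6. From shapes to systems

A single edge is $x+y-R$, with $x,y$ extremal and $d(R)=2$. If it is not a simple root, the vertices of $R$ are invariant, and $X$ is a projective space or a quadric. If it is a simple root $\alpha$, the condition on the diagram is that of §5.2 for $\alpha+\alpha'$ with $\alpha'$ isolated. We get the same varieties, with the factor $A_1$ replaced by its torus.

For the other shapes, the edges of a component of the graph are either all simple roots or all non-simple. In the first case the bonds between their nodes are given by the Cartan numbers.

In the second case the component is a single $a_n$, a tree of roots $a_2$, or the three roots $a_3$ of $D_4$. The only other way for two such edges to meet is to share the black nodes of a diagram $D_n$. In our shapes their common vertex would then be extremal, and would see two white spin nodes without a root. A non-simple component has no excess among its own vertices, since the Dynkin diagram has no cycle.

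Two non-simple components are never linked. They would have adjacent nodes, each color occurring in all edges at the other. Only $\mathsf Q_r$ and row 13 allow this, and there an extremal vertex would see a colored end on a non-simple edge. In rows 7 and 14, a non-simple component gives a cycle, or a colored end attached by a double bond.

Finally, every edge with excess $t$, $t'$ or $t''$ is seen from another extremal vertex. So these vertices obey the rule of §3.2 for ends. In row 6 a colored end would close a cycle.

These rules leave only modules for the shapes of blocks, and leave the systems of Table 4 for the other shapes. For instance, in row 9 either all edges are simple ($X_{19}$), or the triangle is non-simple ($X_{20}$), or the path is non-simple ($X_{21}$).

## 7. Systems with stars

Let $\tau$ be a star, with head $\xi$ of color $x$ and pivot $\gamma$. A node $\beta$ adjacent to its support has $\langle\beta^\vee,\tau\rangle=-1$. So $\beta$ is white and not doubled, and one of its colors $a$ occurs in $\tau$. Outside type $F_4$ this color is private. If $\beta$ is split, $a'$ is its other color. In types $B$ and $C$, Table 2 gives the following.

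> **(★)** Suppose that a localization contains $\beta$ and its neighbor in the support of $\tau$, and that this neighbor lies in the support of no root there. Then its color is the end $x_r$ of a block $\mathsf S_r$, with $\beta=\tau_{r-2}$ and $a=x_{r-1}$.

The color $y$ of a doubled pivot is never extremal, since $2\gamma=2y-2x$ would be divisible by $2$.

### 7.1. The case of type $G_2$

All extremal vertices are colors of $\xi$ or $\gamma$. If $\gamma$ is plain, we get $(\mathrm{OG}(2,7),G_2)$.

Otherwise $\gamma=[yy']$, where $y$ is private and occurs in $\tau$. No root is negative on $y'$, so $y'$ is extremal. Hence $\gamma+\tau=y'-b$ for a vertex $b$. If $b$ is invariant, it occurs in $\gamma$ or in $\tau$. We get $(B_3,\omega_2,\omega_3)$ or $(B_3,\omega_1,\omega_3)$ under $G_2T$.

If $b$ is a color, there is an edge $y'+b-y-R$. The vertex $b$ has degree one, so it is a point block at $y'$ by (N). If $R\neq0$, let $\psi$ be the degree on the block of $R$. Then $\psi-x-y$ gives an extremal vertex in that block, which is excluded. So $R=0$, and we get $(\mathbb S,G_2\times\mathrm{SO}_3)$.

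### 7.2. The case of type $C_m$

By §4.1 the pivot is plain or doubled, of color $y$. Only $x$ and $y$ can be extremal.

If $\gamma$ is doubled, $x$ is the only extremal vertex and $N$ is a single block $\mathsf J_r$. So $\beta$ does not exist. Then $\tau=x-t$, and $2\gamma=2y-2x-t$ has odd degree. Hence $\gamma$ is plain.

Suppose that $\beta+\gamma$ is not a root. Then $x$ is extremal. If $\beta$ exists, (★) and $d(a)=1$ give $r=3$, and $a'$ is extremal. So $\beta$ does not exist, and we get $(\mathrm{Gr}(2,2m+1),C_mT)$.

Suppose that $\sigma=\beta+\gamma$ is a root. If $x$ is not extremal, Lemma 3.2(2) shows that the module at $y$ consists of the point $x$ and a block with one generator, containing $a$. If that block is a point, then $\sigma+\tau=y$. Otherwise $a$ is its end, attached to a node which is adjacent to $\beta$ and has no private color. Both are impossible.

So $x$ is extremal, and so is $y$ by Lemma 3.2(2). Starting from $\sigma=[ya]$, the degree equations give degree one along the whole path. This forces a block $\mathsf S_r$ with $y=x_1$, and we get $(\mathrm{Gr}(k,2m+1),C_mT)$.

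### 7.3. The case of type $B_m$, $m\ge3$

Here $\tau=b_n^*$. All extremal vertices are colors of $\beta$, $\xi$ or $\gamma$.

**(1) No other root involves $\xi$.** Then $\gamma^\vee$ shows that a color $o$ of $\gamma$ is extremal. The other root $\pi$ involving $\gamma$, if there is one, is $\gamma$ or $\gamma+\alpha'$ (for $n=2$), or $b_3'$ (for $n=4$).

*Suppose that $\beta$ does not exist.* Without $\pi$, the vertex $x$ is extremal, so $n=3$. This is $(\mathbb S,\mathrm{Spin}_7\times\mathrm{SO}_2)$. With $\pi$, we have $\pi=2o-x-R$ and $\tau=x-R'$, where $R,R'$ are sums of invariant vertices. For $R=0$ we get $\mathbb P^{15}$ and two quadrics. Otherwise we get $(F_4/P_4,B_4)$ if $R=R'$, and $(E_6/P_1,B_4T)$ if not.

*Suppose that $\beta$ exists and that no color of $\gamma$ lies on two edges.* Then (★) applies at $o$, and all $e$ vanish. The form $x_{r-2}+x_{r-4}+\cdots$ gives an extremal vertex, which must be $a'$. So $r\le4$. As $a'$ sees $\tau$, we have $\tau=x-a$, and $\pi$ exists with negative part $x$. Now $d(x)=d(a)$ gives $r=4$. We get $(\mathbb S,\mathrm{Spin}_7\times\mathrm{GL}_2)$, $(\mathbb S,\mathrm{Spin}_7\times\mathrm{SO}_4)$ and $(E_7/P_7,B_5A_1)$.

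*Suppose that a color of $\gamma$ lies on two edges.* No root is linked to $\gamma$, so we may take this color to be $o$. Write $\gamma=o+u-v-R$ and $\nu=o+v-u-R'$, with $x\in R$. If $\nu=\beta$, then $R=R'=x$ and $\tau=x-v$. This is $(\mathrm{OG}(3,9),\mathrm{Spin}_7)$.

Otherwise (★) applies. If the block contains $u$, then $u$ lies on all its edges, so $R=x+a$. Then $\beta$ (for $r=3$) or $[uv]$ (for $r=4$) has nonzero degree. If it does not contain $u$, then (N) gives $R=x$ and $R'=0$. Now $v-x-a$ shows that $v$ is extremal, which is excluded.

**(2) We have $n=2$, and $\sigma=\beta+\xi$ is a root.** Then $\langle\gamma^\vee,\sigma\rangle=-2$, so $\gamma$ is not paired. If $\gamma$ is plain or doubled, $x$ is the only possible extremal vertex positive on a root. The degrees give $m=3$, and we get $\mathrm{OG}(2,9)$ or $\mathrm{Gr}(2,8)$ under $\mathrm{Spin}_7$.

Let $\gamma=[yy']$. If $\sigma_y=-2$, then $y'$ is extremal and sees $-2y$. So both colors occur in $\sigma$.

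Suppose that both are private. Then $\pm(y-y')$ shows that both are extremal. At $y$ we see $\mathsf S_r$ with $y'=x_r$ and $x=x_{r-1}$, and the degree of $\sigma$ gives $r\le4$. The degrees then determine $\gamma$ and $\tau$. We get $(\mathrm{OG}(2,10),\mathrm{Spin}_7\times\mathrm{SO}_2)$ and $(E_6/P_2,B_4T)$.

Otherwise $y$ is shared with the node $\nu$ preceding $\beta$. The vertex $y'$ is not extremal: it would see $\mathsf Q_r$ with $y=x_{r-1}$, and $\tau_{r-3}$ would be linked to $\gamma$. By Lemma 3.2(2), $a$ is not the only extremal vertex. So $x$ or $y$ is extremal. In both cases all vertices of $\nu,\sigma,\tau,\gamma$ have degree one and these roots have no further terms. This is $(F_4/P_3,B_4)$.

### 7.4. The case of type $F_4$

**(1) The node $\alpha_2$ is black.** The other three nodes are white. Only the colors $p,q$ of $\alpha_1,\alpha_3$ can be extremal.

If $p$ is extremal, it sees $c_3^*=q-p-t$, so it is the only one. By Lemma 3.2(2), $b_3^*$ is a root and $N$ has one generator. So $\alpha_4$ is paired, which $b_3^*$ forbids. Hence $q$ is the only extremal vertex. By Lemma 3.2(2) both stars are roots and $\alpha_4$ is plain. This is $(E_6/P_3,F_4)$.

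Otherwise the nodes are $\beta,\xi,\gamma,\delta$, all white, and $\tau=\xi+\gamma$. Every extremal vertex is a color of $\beta$, $\xi$ or $\gamma$. Let $z$ be the color of $\delta$ occurring in $\tau$. We have $d(x)\ge2$ unless $a=z$.

**(2) $\sigma=\beta+\xi$ is a root.** The colors of $\gamma$ occurring in $\sigma$ are private, so $a$ cannot see $\mathsf W^*$. Hence all extremal vertices are colors of $\gamma$. Such a color occurs in $\sigma$ and fails to see at most two roots, while its module has at least three generators. So $\gamma$ is split and both its colors are extremal. But $x$ and a color of $\delta$ occur in $\gamma$, which contradicts $d(\gamma)=0$.

Assume now that $\sigma$ is not a root. If $\beta$ is plain, neither $x$ nor a color of $\gamma$ can be extremal, and $a$ is positive on no root. This contradicts §4.2.

**(3) $\beta$ is paired.** It is paired with $\delta$, and $\gamma$ is plain. Only $x$ can be extremal and positive on a root. So $\tau=x-a$ and $\beta+\delta=2a-x-y$, where $y$ is the color of $\gamma$. This is $X_{15}$.

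**(4) $\beta$ is split and $a\ne z$.** The form $a'+\delta^\vee-x-2a$ shows that $a'$ or a color of $\delta$ is extremal. This vertex cannot see $\tau$, which has two negative terms. So it is also a color of $\gamma$, and we are in the situation of §6.1. If it is shared with $\delta$, the two edges are linked, which leaves no room for $x$. If it is shared with $\beta$, then $x$ occurs in both edges, so $d(x)=1$. Both are impossible.

**(5) $\beta=[au]$ and $\delta=[av]$.** Neither $u$ nor $v$ is extremal. Indeed, $v$ is not a color of $\beta$ or $\gamma$. If $u$ is a color of $\gamma$, then $\beta+\gamma$ would have negative degree. If not, $u$ would see $\mathsf W^*$ with $a=x_1$, and $\tau_2$ would be linked to $\beta$.

So $u+v$ is negative on some root. This root can only be $\gamma=[bb']$, with $v$ and $b$ private and $b$ occurring in $\delta$. Then $u+v+b'$ shows that $b'$ is extremal. It sees the path $\beta,\delta$ with excess $x+b$, a contradiction.

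## 8. Proof of the main theorem

### 8.1. Restoring the symplectic stars

**Proposition 8.1.** *A smooth system with a star as in §4.1 gives a projective space, a quadric, a Grassmannian, or an even or odd symplectic Grassmannian.*

*Proof.* By Lemma 4.1, contracting all such stars gives a system found above. To undo a contraction, one chooses a component $C_k$ whose last node is split or paired, an integer $m>k$, and a nonzero part $R$ of the negative part of the root at that node. The sum $R$ consists of invariant vertices and, if $k\ge2$, of one private color of a plain or split node $\alpha_{k-1}$.

For $k=1$, our lists allow this for projective spaces, quadrics, the Grassmannians $\mathrm{Gr}(2,n)$, $\mathrm{IG}(2,5)$ and $X_9$. For $X_9$, the new vertex $x$ would be extremal and would see a triangle with excess $2t$.

For $k\ge2$, they allow it for the Lagrangian Grassmannians with a single root, for $\mathsf W$, and for rows 10, 14, 18, 19 and 22.

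In each case the model is built from the symplectic space $\mathbb C^{2k}$, and replacing this space by $\mathbb C^{2m}$ gives a model of the new system. If the negative part is $2t$ or $t+t'$ and $R=t$, the quadric is to be viewed as $\mathrm{IG}(2,4)$ or $\mathrm{Gr}(2,4)$. ∎

Together with Sections 4–7, this proves the first assertion of Theorem 1.4.

### 8.2. The exceptional varieties

The systems labelled $X_1,\dots,X_{21}$ satisfy the axioms of Section 2, so the varieties exist. Each vertex after the semicolon in Table 1 has a witness which is a sum of at most five roots. For example, in row 9,
$$[ay]+[by]+[ab]+[ou]=b+y-2v,\qquad [ou]+[ov]+[ab]=o-y,$$
and $u$ is symmetric to $v$. Each vertex before the semicolon has degree one, and its localization is that of a module listed in Table 1. So the $X_i$ are smooth by Proposition 3.1.

The dimension is $|\Delta|-1$ plus the number of positive roots of $G$ not supported on black nodes. The index is $\sum m_xd(x)$. Here $m_x=1$, except for the color of a plain or paired node $\alpha$, where $m_x$ is the value of $\alpha^\vee$ on the sum of those positive roots [Ti, §30].

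The resulting pairs (dimension, index) are distinct. Comparing them with those of flag varieties and of the varieties of Theorem 1.1 leaves four coincidences: $X_1,X_3,X_7,X_9$ with $G_2/P_2$, $\mathrm{Gr}(2,9)$, $\mathrm{Gr}(2,6)$, $\mathrm{LG}(3,6)$. There $h^0(\mathcal O(1))$ equals $13,31,14,13$ for the former and $14,36,15,14$ for the latter. This completes the proof of Theorem 1.4. ∎

**Remark 8.2.** The variety $X_{11}$ can be constructed directly. Let $U$ and $\mathcal S$ be the tautological and spinor bundles on $\mathrm{OG}(2,7)$, with $\det\mathcal S=\mathcal O(1)$. Consider the quadric bundle $\{\det\varphi=s^2\}\subset\mathbb P(U\otimes\mathcal S\oplus\mathcal O)$. Its divisor $s=0$ is the full flag variety, with normal bundle $\omega_1+\omega_3-\omega_2$. Blowing down the $\alpha_2$-lines gives $X_{11}$.

Thus $X_{11}$ and its blow-up have two orbits each. This variety does not appear in the list of [Pa, Theorem 0.2], a result we have not used. It has the dimension and index of the zero locus of a general spinor in $\mathrm{OG}(3,9)$. Zero loci of this kind are studied by Frassineti and Manivel [FM].
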